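\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\MCM}{MCM}
\DeclareMathOperator{\gl}{gl.dim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\HH}{HH}
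\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\RG}{\mathbf R\Gamma}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ses}[3]{0\to #1\to #2\to #3\to 0}

\begin{document}

\title[Cluster tilting modules and rational singularities]{Cluster tilting modules, endomorphism rings of finite global dimension and rational singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{13C14, 13D07, 14B05, 16G50}
\keywords{Cluster tilting, Ext vanishing, non-commutative resolutions, rational singularities}

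\begin{abstract}
Burban--Iyama--Keller--Reiten and Dao--Huneke determined which reduced plane curve singularities have a cluster tilting module. For every $n\geq 2$ we determine all Cohen-Macaulay local rings of dimension one or two that have an $n$-cluster tilting module, with no assumption on completeness, characteristic or residue field. The main tool is a splitting theorem for normal domains having a faithful module whose endomorphism ring has finite global dimension. In characteristic zero it shows that such domains have rational singularities, which answers questions of Stafford--Van den Bergh and Dao--Iyama--Takahashi--Vial. We also show that a complex hypersurface singularity with a cluster tilting module has corank at most five.
\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\m,k)$ be a Cohen-Macaulay local ring of dimension $d$. We write $\MCM(R)$ for its category of maximal Cohen-Macaulay modules, and $\add(M)$ for the summands of finite direct sums of copies of a module $M$. The following notion is due to Iyama \cite{I}.

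\begin{dfn}
Let $n\geq 1$. A module $M\in\MCM(R)$ is \emph{$n$-cluster tilting} if
\begin{align*}
\add(M)&=\{X\in\MCM(R)\mid \Ext^i_R(M,X)=0 \text{ for } 0<i<n\}\\
&=\{X\in\MCM(R)\mid \Ext^i_R(X,M)=0 \text{ for } 0<i<n\}.
\end{align*}
\end{dfn}

A $1$-cluster tilting module exists exactly when $R$ has finite Cohen-Macaulay type. The $2$-cluster tilting modules are the cluster tilting modules of \cite{BIKR,DH}. A regular ring is $n$-cluster tilting over itself for all $n$, so the problem is to find the singular rings that have such a module. For plane curves the answer is known.

\begin{thm}[{\cite[Theorem A]{DH}}]\label{known}
Let $R=k[[x,y]]/(f)$ be reduced, where $k$ is algebraically closed of characteristic different from $2$. Then $R$ has a $2$-cluster tilting module if and only if no prime factor of $f$ lies in $(x,y)^2$.
\end{thm}

Burban, Iyama, Keller and Reiten \cite{BIKR} first proved this in characteristic $0$. Dao and Huneke also proved the ``if'' part with any complete regular local ring of dimension $2$ in place of $k[[x,y]]$. Later Iyama and Wemyss \cite{IW}, working with the threefold $uv=f(x,y)$, removed the restrictions on $k$ and treated non-reduced $f$ with a modified definition. All these results start from a hypersurface. Our first theorem starts from an arbitrary ring, allows every $n\geq2$, and covers dimension two as well.

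\begin{thmA}
Let $(R,\m,k)$ be a singular Cohen-Macaulay local ring of dimension $d\in\{1,2\}$, and let $n\geq 2$. Then $R$ has an $n$-cluster tilting module if and only if $n=2$ and one of the following holds:
\begin{enumerate}
\item $d=1$, $R$ is reduced of embedding dimension $2$, and $R/\p$ is regular for every minimal prime $\p$.
\item $d=2$ and $\gr_\m(R)\cong k[s^3,s^2t,st^2,t^3]$ as standard graded $k$-algebras.
\end{enumerate}
\end{thmA}

The surface case rests on a general theorem about endomorphism rings.

\begin{thmB}
Let $R$ be a Noetherian normal domain, not necessarily local or Cohen-Macaulay. Suppose that $\gl\End_R(M)<\infty$ for some finitely generated faithful module $M$. Then for every proper birational morphism $Y\to\Spec R$ with $Y$ integral, the map $R\to\RG(Y,\cO_Y)$ has a left inverse in the derived category of $R$. In particular, if $R$ is quasi-excellent and contains $\QQ$, then $R$ has rational singularities.
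\end{thmB}

Stafford and Van den Bergh proved rationality for centres of homologically homogeneous algebras, and so for Gorenstein varieties with a non-commutative crepant resolution. They asked whether this hypothesis can be weakened \cite[Question 5.2]{SV}. Dao, Iyama, Takahashi and Vial raised the question for arbitrary faithful modules \cite[Question 3.1]{DITV}. Using Grothendieck groups, they settled it for excellent henselian surfaces with algebraically closed residue field. They also settled it for standard graded Cohen-Macaulay algebras over subfields of $\CC$ that are rational away from the vertex. Theorem B needs none of these hypotheses.

In higher dimension we obtain necessary conditions rather than a classification.

\begin{thmC}
Let $R$ be a singular Cohen-Macaulay local ring of dimension $d\geq2$ with an $n$-cluster tilting module, where $n\geq1$.
\begin{enumerate}
\item $\wh R$ is a pseudo-rational isolated singularity. It is a rational singularity if it contains $\QQ$.
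\item $n\leq d$. If $R$ is Gorenstein and $n\geq 2$, then either $n=d-1$, or $n=2$ and $\wh R$ is a hypersurface of odd dimension.
\item If $\wh R\cong\CC[[x_0,\dots,x_d]]/(f)$ with $d\geq3$, then the minimal exponent of $f$ exceeds $\lfloor d/2\rfloor$, and the Hessian of $f$ at the origin has corank at most $5$.
\end{enumerate}
\end{thmC}

For $n=1$, part (1) shows that complete Cohen-Macaulay local rings of finite Cohen-Macaulay type and dimension at least two are pseudo-rational. For standard graded rings over $\CC$, rationality can be read off from the classification in \cite{EH}. By (2), (3) and Kn\"orrer periodicity, the existence problem for $2$-cluster tilting modules over complete Gorenstein local $\CC$-algebras with residue field $\CC$ reduces to dimension at most five. Part (2) combines known arguments, which we credit in Section \ref{general}.

Section \ref{notation} fixes notation and recalls standard facts. Theorem B is proved in Section \ref{rational}, and the first two parts of Theorem C in Section \ref{general}. Sections \ref{dim1} and \ref{dim2} prove Theorem A. Section \ref{hyper} treats hypersurfaces of higher dimension.

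\section{Notation and preliminary results}\label{notation}

Outside Section \ref{rational}, $(R,\m,k)$ is a Cohen-Macaulay local ring of dimension $d$ and $R$-modules are finitely generated. We write $X^*=\Hom_R(X,R)$, and $\omega$ for the canonical module when it exists.

\subsection{Endomorphism rings and approximations}\label{approx}
A module $M$ is a \emph{generator} if $R$ is a summand of $M$, or equivalently if $R\in\add(M)$. If $M$ is $n$-cluster tilting, then $\add(M)$ contains $R$, and it contains $\omega$ when this exists.

Let $M$ be a generator, let $A=\End_R(M)$, and let $e\in A$ be the projection onto a summand $R$. The functor $\Hom_R(M,-)$ identifies $\add(M)$ with the finitely generated projective right $A$-modules, and $\Hom_R(M,N)e\cong N$. For any module $N=N_0$ there are exact sequences
\begin{equation}\label{res}
\ses{N_{j+1}}{M_j}{N_j},\qquad M_j\in\add(M),
\end{equation}
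which stay exact under $\Hom_R(M,-)$; see \cite[Construction 3.5]{DH}. The next lemma is a form of a criterion in \cite{I}.

\begin{lem}\label{criterion}
Let $M\in\MCM(R)$ be a generator with $\Ext^i_R(M,M)=0$ for $0<i<n$. Consider the conditions:
\begin{enumerate}
\item Every $X\in\MCM(R)$ with $\Ext_R^i(M,X)=0$ for $0<i<n$ lies in $\add(M)$.
\item $\pd_A\Hom_R(M,X)\leq n-1$ for all $X\in\MCM(R)$.
\end{enumerate}
Then $(1)$ implies $(2)$, and $(2)$ implies $\gl A<\infty$. If $\omega$ exists and lies in $\add(M)$, then $(2)$ implies that $M$ is $n$-cluster tilting.
\end{lem}

\begin{proof}
Apply \eqref{res} to $X\in\MCM(R)$. Induction on $j$ gives $\Ext^i_R(M,X_j)=0$ for $0<i\leq j<n$. So (1) gives $X_{n-1}\in\add(M)$, which is equivalent to (2). A second syzygy of a finitely generated $A$-module has the form $\Hom_R(M,N)$, and $N_d\in\MCM(R)$. Hence (2) gives $\gl A\leq d+n+1$.

Assume (2) and $\omega\in\add(M)$. We may suppose $n\geq2$. If $\Ext_R^i(X,M)=0$ for $0<i<n$, then $\Ext^1_R(X,X_1)$ embeds in $\Ext_R^{n-1}(X,X_{n-1})=0$, so $X$ is a summand of $M_0$. Suppose instead that $\Ext_R^i(M,X)=0$ for $0<i<n$. Canonical duality gives an exact sequence
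$$0\to X\to\omega^{\oplus a_1}\to\cdots\to\omega^{\oplus a_{n-1}}\to X'\to0$$
with $X'\in\MCM(R)$, and it stays exact under $\Hom_R(M,-)$. By (2) for $X'$, the module $\Hom_R(M,X)$ is projective. Thus $X\in\add(M)$.
\end{proof}

\subsection{Rational and pseudo-rational singularities}\label{pseudo}
Let $R$ be a complete Cohen-Macaulay normal domain. It is \emph{pseudo-rational} if $H^d_\m(R)\to H^d_\m(\RG(Y,\cO_Y))$ is injective for every proper birational $Y\to\Spec R$ with $Y$ normal \cite{LT}. For $d=2$ this is equivalent to $R$ being \emph{rational}, that is, to $H^1(Y,\cO_Y)=0$ for a resolution $Y$ \cite[\S2]{LT}.

We also use Kov\'acs' criterion \cite{Ko}, in the generality of \cite[\S9]{Mu}: a quasi-excellent domain $R\supset\QQ$ has rational singularities if $R\to\RG(Y,\cO_Y)$ has a left inverse for a resolution $Y$.

\subsection{Rational surface singularities}\label{surfaces}
Let $R$ be a singular complete rational surface singularity, $\pi\colon Y\to\Spec R$ its minimal resolution, and $U\subset Y$ the punctured spectrum. Let $\cK$ be the canonical line bundle of $Y$, so that $H^0(\cK)=\omega$. Degrees on exceptional curves are computed over $k$. The following facts hold for any residue field; see \cite{Li}, in particular Theorems 4.1 and 12.1.
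\begin{itemize}
\item[(L1)] $H^2$ vanishes on coherent sheaves, and $H^1$ vanishes on globally generated ones. So $\Ext^1_Y(\cF,-)$ is right exact for a vector bundle $\cF$.
\item[(L2)] A line bundle of non-negative degree on each exceptional curve is globally generated. By minimality, $\cK$ is such a bundle.
\item[(L3)] $\pi$ is projective, $\m\cO_Y=\cO_Y(-Z)$ for a divisor $Z$, and $H^0(\cO_Z)=k$.
\end{itemize}

For $X\in\MCM(R)$ put $\wt X=\pi^*X/\text{torsion}$, as in \cite{AV,Wu}. This sheaf is globally generated. If $\cG$ is torsion-free, then $\Hom_Y(\wt X,\cG)=\Hom_R(X,H^0(\cG))$. If moreover $\cG$ contains $\wt X$ and agrees with it on $U$, then
\begin{equation}\label{sandwich}
H^0(\cG)=X,
\end{equation}
because $X\subset H^0(\cG)\subset H^0(U,\wt X)=X$. Take for $\cG$ the double dual of $\wt X$. As $H^1(\wt X)=0$, the finite length sheaf $\cG/\wt X$ has no sections. Hence $\wt X$ is a vector bundle. By (L2), $\wt\omega=\cK$.

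\section{Global dimension of endomorphism rings and rational singularities}\label{rational}

In this section $R$ is a Noetherian normal domain with fraction field $Q$. To prove Theorem B we let $\RG(Y,\cO_Y)$ act on a perfect complex over the endomorphism ring, and then take a trace in the manner of Hattori and Stallings.

\begin{proof}[Proof of Theorem B]
Put $A=\End_R(M)$. Let $P$ be a finitely generated projective right $A$-module. For $u\in\End_A(P)$, let $\tr(u)$ be the trace of $u\otimes1$ on the $Q$-vector space $P\otimes_AM_Q$. This operator comes from an endomorphism of the finitely generated $R$-module $P\otimes_AM$, so its eigenvalues are integral over $R$. Since $R$ is normal, $\tr(u)\in R$.

Now let $P$ be a bounded complex of such modules. Define
$$\tau\colon\Hom_A(P,P)\to R$$
by $\tau(u)=\sum_i(-1)^i\tr(u^i)$ in degree $0$, and by zero in the other degrees. The identity $\tr(uv)=\tr(vu)$ shows that $\tau$ kills null-homotopic maps. So $\tau$ is a map of complexes of $R$-modules.

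Let $\pi\colon Y\to\Spec R$ be the given morphism, and let $C$ be the ordered \v{C}ech complex of $\cO_Y$ for a finite affine cover. It represents $\RG(Y,\cO_Y)$, and cup product makes it a differential graded $R$-algebra. Since $M^*$ is a right $A$-module, $D=C\otimes_RM^*$ is a bounded complex of right $A$-modules. The algebra $C$ acts on it from the left by $A$-linear maps.

The complex $D$ is the \v{C}ech complex of the coherent sheaf $\pi^*(M^*)$. As $\pi$ is proper, its cohomology is finitely generated. Since $A$ is Noetherian of finite global dimension, there is a quasi-isomorphism $q\colon P\to D$, where $P$ is a bounded complex of finitely generated projective $A$-modules. Consider the maps of complexes of $R$-modules
$$C\xrightarrow{\ c\,\mapsto\, c\cdot q\ }\Hom_A(P,D)\xleftarrow{\ q\circ-\ }\Hom_A(P,P)\xrightarrow{\ \tau\ }R.$$
The middle one is a quasi-isomorphism, so we obtain a morphism $C\to R$ in the derived category. It sends the class of $1$ to
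$$\tau(\mathrm{id}_P)=\sum_i(-1)^i\dim_Q(P^i\otimes_AM_Q).$$
Because $\pi$ is birational, $P_Q$ is quasi-isomorphic to $M_Q^*$. Because $M$ is faithful, $M_Q\neq0$ and $A_Q=\End_Q(M_Q)$ is a matrix algebra. Therefore the sum equals $\dim_Q(M_Q^*\otimes_{A_Q}M_Q)=1$, and we have the required left inverse. The last assertion follows from Kov\'acs' criterion.
\end{proof}

\begin{cor}\label{pseudorat}
If in Theorem B the ring $R$ is complete local and Cohen-Macaulay, then it is pseudo-rational.
\end{cor}

\begin{proof}
Apply $H^d_\m$ to the split map $R\to\RG(Y,\cO_Y)$.
\end{proof}

\begin{rmk}
Suppose $R\supset\QQ$, and let $A$ be any module-finite $R$-algebra of finite global dimension with $A_Q\neq0$. Repeat the proof with $A$ in place of both $M$ and $M^*$. Then $\tau(\mathrm{id}_P)=\dim_QA_Q$ is a unit, so the conclusion of Theorem B still holds. This covers orders that are not endomorphism rings.
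\end{rmk}

\section{Cluster tilting modules in arbitrary dimension}\label{general}

We first show that a cluster tilting module forces an isolated singularity. For $n=1$ this is due to Auslander \cite{Au} for complete rings and to Huneke and Leuschke \cite{HL} in general. We follow Auslander's functorial approach. The computation of $\Ext_A(F,A)$ below is a standard one in Iyama's theory \cite{I}.

\begin{thm}\label{isolated}
Let $M\in\MCM(R)$ be $n$-cluster tilting. Then $\wh R_\p$ is regular for every non-maximal prime $\p$ of $\wh R$.
\end{thm}

\begin{proof}
Use the notation of \ref{approx}. Let $F\neq0$ be a finitely generated right $A$-module with $Fe=0$, and write a projective resolution of $F$ as $\Hom_R(M,M_\bullet)$. Multiplying by $e$ shows that $\cdots\to M_1\to M_0\to0$ is exact. Let $K_j$ be the image of $M_j\to M_{j-1}$. Then $K_1=M_0$ and $K_2\in\MCM(R)$. Lemma \ref{criterion} gives $\pd_AF\leq n+1$.

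We have $\Ext^i_A(F,A)=H^i(\Hom_R(M_\bullet,M))$. This vanishes for $i=0,1$. For $0<j<n$ there are injections
$$\Ext_A^{j+1}(F,A)\hookrightarrow\Ext^1_R(K_j,M)\hookrightarrow\cdots\hookrightarrow\Ext_R^j(K_1,M)=0.$$
Since $F\neq0$ has finite projective dimension, it follows that $\Ext^{n+1}_A(F,A)\neq0$.

Suppose that $x\in\m$ is a nonzerodivisor on $F$. The bound $\pd_A(F/xF)\leq n+1$ makes multiplication by $x$ surjective on $\Ext_A^{n+1}(F,A)$, contradicting Nakayama's lemma. Thus every such $F$ has depth $0$ over $R$.

Let $B=A/AeA$ be the stable endomorphism ring of $M$. By what we have just shown, $B/H^0_\m(B)=0$. So $B$ has finite length, and $\wh M$ is locally free on the punctured spectrum of $\wh R$. Finally, $\gl\wh A<\infty$ by Lemma \ref{criterion} and \cite[Lemma 3.5]{DITV}. Hence $\wh R/\p$ has a finite resolution by modules in $\add(\wh M)$. Localizing at $\p$ gives a finite free resolution of the residue field of $\wh R_\p$.
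\end{proof}

\begin{prop}\label{completion}
A module $M\in\MCM(R)$ is $n$-cluster tilting if and only if $\wh M$ is $n$-cluster tilting over $\wh R$.
\end{prop}

\begin{proof}
A module $X$ lies in $\add(M)$ if and only if the composition map $\Hom_R(M,X)\otimes_R\Hom_R(X,M)\to\End_R(X)$ is onto. This and the vanishing of $\Ext$ can be tested after completion, which proves the ``if'' part.

Let $M$ be $n$-cluster tilting. By Theorem \ref{isolated}, every $X\in\MCM(\wh R)$ is locally free on the punctured spectrum. By \cite[\S\S2--3]{Ta}, such an $X$ is a summand of $\wh N$ for some $N\in\MCM(R)$. (Up to free summands, $X$ is a summand of a $d$th syzygy of a module of finite length.) Hence condition (2) of Lemma \ref{criterion} passes to $\wh M$. It remains to show that $\omega_{\wh R}\in\add(\wh M)$.

Choose $N\in\MCM(R)$ such that $\omega_{\wh R}$ is a summand of $\wh N$. For $0<j<n$ let $W_j$ be a $(j-1)$th syzygy of $M$. Dimension shifting gives $\Ext^i_R(M,W_j)=0$ for $j\leq i<n$. For $j=n-1,\dots,1$ in turn, replace $N$ by the middle term of the extension
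$$\ses{N}{N'}{W_j^{\oplus a}}$$
defined by generators of $\Ext^1_R(W_j,N)=\Ext_R^j(M,N)$. After step $j$ we have $\Ext^i_R(M,N')=0$ for $j\leq i<n$. So the original $N$ embeds in some $M'\in\add(M)$ with cokernel in $\MCM(R)$. The projection $\wh N\to\omega_{\wh R}$ then extends to $\wh{M'}$, and $\omega_{\wh R}$ is a summand of $\wh{M'}$.
\end{proof}

The first part of the next proposition uses an argument from \cite{ABS,HH}. The second uses the periodicity idea of Herzog \cite{He} and Erdmann--Holm \cite{ErH}.

\begin{prop}\label{bounds}
Let $R$ be singular of dimension $d\geq1$, with an $n$-cluster tilting module $M$ for some $n\geq2$.
\begin{enumerate}
\item If $R$ is not Gorenstein, then $n\leq d$.
\item If $R$ is Gorenstein and $n\neq d-1$, then $n=2$, $d$ is odd, and $\wh R$ is a hypersurface.
\end{enumerate}
\end{prop}

\begin{proof}
By \ref{isolated} and \ref{completion} we may assume that $R$ is a complete isolated singularity.

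(1) Let $a,b$ be part of a minimal generating set of $\omega$. Then $a\otimes b-b\otimes a$ is nonzero in $\omega\otimes_R\omega$. It vanishes on the punctured spectrum, where $\omega$ is invertible, so $H^0_\m(\omega\otimes_R\omega)\neq0$. Now
$$\mathbf R\Hom_R(\omega,R)\simeq\mathbf R\Hom_R(\omega\otimes_R^{\mathbf L}\omega,\omega),$$
and $\Tor^R_i(\omega,\omega)$ has finite length for $i>0$. By local duality, $\Ext^d_R(\omega,R)$ is the Matlis dual of $H^0_\m(\omega\otimes_R\omega)$, so it is nonzero. Since $R,\omega\in\add(M)$, we get $n\leq d$.

(2) In the stable category of $\MCM(R)$, Auslander--Reiten duality says that $\underline{\Hom}(X,N)$ is Matlis dual to $\underline{\Hom}(N,X[d-1])$; see \cite[Chapter 3]{Yo}. Put $s=d-1-n\neq0$. For $0<i<n$, the module $\Ext^i_R(M,M[s])$ is dual to $\Ext_R^{n-i}(M,M)=0$. Thus $[s]$ permutes the finitely many non-free indecomposable summands of $M$, and $M$ has bounded Betti numbers. So does $k$, since it has a finite resolution by modules in $\add(M)$. Therefore $R$ is a hypersurface \cite[\S8.1]{Av}, and $M[2]\cong M$ stably.

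As $R$ is singular, $M$ is not free. Hence $\Ext_R^2(M,M)\cong\underline{\End}(M)\neq0$, and $n=2$. If $d$ were even, $\Ext^1_R(M,M)$ would be dual to $\underline{\End}(M)$. So $d$ is odd.
\end{proof}

\begin{proof}[Proof of Theorem C, parts $(1)$ and $(2)$]
By Theorem \ref{isolated} and Serre's criterion, $\wh R$ is a normal domain with an isolated singularity. The module $\wh M$ is faithful, and its endomorphism ring has finite global dimension. Now apply Theorem B, Corollary \ref{pseudorat} and Proposition \ref{bounds}.
\end{proof}

\section{Existence of cluster tilting modules in dimension 1}\label{dim1}

Let $(S,\n,k)$ be a complete regular local ring of dimension $2$, possibly of mixed characteristic. Let $f=f_1\cdots f_r$ be a product of pairwise non-associate primes of $S$. A module $X$ is \emph{rigid} if $\Ext^1(X,X)=0$.

The following description of rigid modules is known for $S=k[[x,y]]$ \cite{BIKR,DH,IW}. We prove it by a dimension count, which needs neither a coefficient field nor Kn\"orrer periodicity.

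\begin{prop}\label{rigid}
Let $R=S/(f)$. Every indecomposable rigid $X\in\MCM(R)$ is isomorphic to $S/(g)$ for a divisor $g$ of $f$.
\end{prop}

\begin{proof}
Let $0\to F_1\xrightarrow{\varphi}F_0\to X\to0$ be a minimal free resolution over $S$. Both free modules have the same rank $\mu$, and it suffices to show $\mu=1$. The change of rings sequence
$$0\to\Ext^1_R(X,X)\to\Ext^1_S(X,X)\to\Hom_R(X,X)$$
shows that the torsion $S$-module $\Ext_S^1(X,X)$ has positive depth, hence projective dimension at most $1$. There is an exact sequence
$$0\to\Lambda\to\End_S(F_0)\times\End_S(F_1)\xrightarrow{\ \partial\ }\Hom_S(F_1,F_0)\to\Ext^1_S(X,X)\to0,$$
where $\partial(\alpha,\beta)=\alpha\varphi-\varphi\beta$. So the image of $\partial$ is free of rank $\mu^2$, and the subalgebra $\Lambda$ is an $S$-module direct summand of rank $\mu^2$. Consequently $B=\Lambda/\n\Lambda$ is a subalgebra of $M_\mu(k)\times M_\mu(k)$ of dimension $\mu^2$.

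The natural surjection $\Lambda\to\End_R(X)$ has kernel $\{(\varphi h,h\varphi)\mid h\colon F_0\to F_1\}$. This kernel maps to zero in $B$, as $\varphi$ has entries in $\n$. So $B$ is a quotient of the local ring $\End_R(X)$.

Let $J$ be the radical of $B$ and $\delta=\dim_kB/J$. Each of the two $B$-modules $F_i/\n F_i$ has a composition series with factors of dimension $\delta$. In adapted bases, $J$ acts by strictly upper triangular block matrices with blocks of size $\delta$. These form a space of dimension $(\mu^2-\mu\delta)/2$. Therefore
$$\mu^2=\delta+\dim_kJ\leq\delta+\mu^2-\mu\delta,$$
and $\mu=1$.
\end{proof}

\begin{prop}\label{chains}
Let $R=S/(f)$, and let $M$ be $2$-cluster tilting. Then $f_i\notin\n^2$ for all $i$. After renumbering the $f_i$, we have $\add(M)=\add\big(\bigoplus_{j=1}^rS/(f_1\cdots f_j)\big)$.
\end{prop}

\begin{proof}
For $g\mid f$, the periodic resolution of $S/(g)$ gives
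\begin{equation}\label{ext}
\Ext^1_R(S/(g),X)=(0:_Xf/g)/gX.
\end{equation}
For $X=S/(g')$ with $g'\mid f$, this is $(\gcd(g,g'))/(g,g')$. It vanishes only if one of $g,g'$ divides the other. By Proposition \ref{rigid}, the indecomposable summands of $M$ are therefore $S/(g_1),\dots,S/(g_t)$ for a strict chain of divisors $1=g_0\mid g_1\mid\cdots\mid g_t=f$. It suffices to show that no quotient $h=g_j/g_{j-1}$ lies in $\n^2$, since an element of $\n\setminus\n^2$ is prime.

Suppose $h\in\n^2$. Write $\n=(x,y)$ and $h=xa+yb$ with $a,b\in\n$. Put
$$\varphi=\begin{pmatrix}x&-b\\ y&a\end{pmatrix},\qquad X=\coker(g_{j-1}\varphi\colon S^2\to S^2).$$
As $\det\varphi=h$, the module $X$ is killed by $g_j$ and lies in $\MCM(R)$.

We check that \eqref{ext} vanishes for each $g=g_l$. If $l\geq j$, then $f/g_l$ is coprime to $g_j$, so it is a nonzerodivisor on $X$. If $l<j$ and $(f/g_l)v\in g_{j-1}\varphi S^2\subset g_lS^2$, then $v\in g_lS^2$, because $f/g_l$ is coprime to $g_l$. Thus $\Ext^1_R(M,X)=0$ and $X\in\add(M)$.

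Since $X$ is minimally generated by two elements, $X\cong S/(g_l)\oplus S/(g_{l'})$ for some $l,l'$. The first Fitting ideal over $S$ of this sum is principal, while that of $X$ is $g_{j-1}\n$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem A for $d=1$]
Let $M$ be $n$-cluster tilting. By \ref{isolated} and \ref{bounds}, $n=2$ and $\wh R=S/(f)$ with $S$ and $f$ as above. So $R$ is reduced of embedding dimension $2$. By \ref{completion} and \ref{chains}, each $S/(f_i)$ is regular, and
$$\wh M\cong\bigoplus_{j=1}^r\big(S/(f_1\cdots f_j)\big)^{\oplus m_j}\quad\text{with all } m_j>0.$$
The rank of $\wh M$ at $(f_i)$ is $m_i+\dots+m_r$, and these numbers are distinct. But this rank depends only on the minimal prime of $R$ below $(f_i)$. Hence exactly one $(f_i)$ lies over each minimal prime $\p$ of $R$. The ring $\wh R/\p\wh R$ is Cohen-Macaulay and generically reduced, so it equals $S/(f_i)$. Thus $R/\p$ is regular.

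Conversely, suppose (1) holds, and let $\p_1,\dots,\p_r$ be the minimal primes of $R$. Then $\wh R$ embeds in the product of the regular rings $\wh R/\p_i\wh R$. So $\wh R=S/(f_1\cdots f_r)$ is reduced, with $\p_i\wh R=(f_i)$ and $f_i\notin\n^2$. The completion of $M=\bigoplus_jR/(\p_1\cap\dots\cap\p_j)$ is $\bigoplus_jS/(f_1\cdots f_j)$. By \cite[Theorem 4.7]{DH}, which holds for every complete regular $S$ of dimension $2$, this module is $2$-cluster tilting. Now apply Proposition \ref{completion}.
\end{proof}

\begin{eg}
Let $R=\CC[x,y]_{(x,y)}/(y^2-x^2-x^3)$. This is a singular domain, so it has no $2$-cluster tilting module, although its completion has one.
\end{eg}

\section{Existence of cluster tilting modules in dimension 2}\label{dim2}

Theorem C reduces the surface case to rational singularities. In the next two statements $R$ is as in \ref{surfaces}, and we use the notation introduced there.

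\begin{lem}\label{lift}
Let $X\in\MCM(R)$, and let $\cG$ be a torsion-free coherent sheaf on $Y$ with $H^1(\cG)=0$. If $\Ext^1_R(X,H^0(\cG))=0$, then $\Ext^1_Y(\wt X,\cG)=0$.
\end{lem}

\begin{proof}
An extension $\ses{\cG}{\cF}{\wt X}$ is exact on global sections, and there it splits. As $\cF$ is torsion-free, a splitting $X\to H^0(\cF)$ induces a splitting $\wt X\to\cF$.
\end{proof}

\begin{prop}\label{curve}
If $R$ has a $2$-cluster tilting module $M$, then $Z\cong\PP^1_k$ and $Z^2=-3$.
\end{prop}

\begin{proof}
Put $\cM=\wt M$. We proceed in three steps.

\emph{Step 1. If $E$ is an exceptional curve with $\cK\cdot E=0$, then $\cM|_E$ is trivial.}
The bundle $\cK|_E$ is globally generated of degree $0$, hence trivial. By adjunction, $\cO_E(E)\cong\omega_E$. Write $\cM|_E=\cO_E^{\oplus a}\oplus\cP$ with $a$ maximal. Since $\cP$ is globally generated and $H^0(\cO_E)$ is a field, a nonzero map $\cP\to\cO_E$ would split. So $\Hom(\cP,\cO_E)=0$, and Serre duality gives $H^1(\cP\otimes\omega_E)=0$.

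Let $\cG\subset\cM(E)$ be the preimage of $\cP\otimes\omega_E\subset\cM(E)|_E$. We have an exact sequence
$$\ses{\cM}{\cG}{\cP\otimes\omega_E}.$$
Thus $H^1(\cG)=0$, and $H^0(\cG)=M$ by \eqref{sandwich}. Lemma \ref{lift} gives $\Ext^1_Y(\cM,\cG)=0$, so $\Ext^1_Y(\cM,\cP\otimes\omega_E)=0$ by (L1). By Serre duality on $E$, this says that $\Hom(\cP,\cM|_E)=0$. Hence $\cP=0$.

\emph{Step 2. Every globally generated line bundle $\cL$ has a resolution $\ses{\wt M_1}{\wt M_0}{\cL}$ with $M_0,M_1\in\add(M)$.}
Take a sequence $\ses{M_1}{M_0}{H^0(\cL)}$ as in \eqref{res}. Since $H^0(\cL)$ has positive depth, $M_1\in\MCM(R)$. Also $\Ext^1_R(M,M_1)=0$, so $M_1\in\add(M)$.

Let $\cN$ be the kernel of the surjection $\wt M_0\to\cL$. The map $\Hom_Y(\cM,\wt M_0)\to\Hom_Y(\cM,\cL)$ is onto by the choice of $M_0$, and $\Ext^1_Y(\cM,\wt M_0)=0$ by Lemma \ref{lift}. Hence $\Ext_Y^1(\cM,\cN)=0$.

We have $\wt M_1\subset\cN$, with quotient $\cH$ supported on $Z$. As $\cK$ is globally generated, $\cH\otimes\cK$ is a quotient of a finite sum of copies of $\cN$. So $\Ext^1_Y(\wt M_1,\cH\otimes\cK)=0$ by (L1). By Grothendieck duality, the Matlis dual of this module is $\Ext^1_Y(\cH,\wt M_1)$. Therefore the torsion sheaf $\cH$ is a summand of the torsion-free sheaf $\cN$, and $\cH=0$.

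\emph{Step 3. Conclusion.}
Suppose $\cK\cdot E=0$ for some exceptional curve $E$. Taking determinants in Step 2 and using Step 1, we find that every globally generated line bundle has degree $0$ on $E$. This is false for a very ample bundle. So $\cK\cdot E\geq1$ for every exceptional curve $E$.

On the other hand, $\Ext^1_R(\omega,R)=0$, so $H^1(\cK^{-1})=0$ by Lemma \ref{lift}. Then $H^1(\cK^{-1}|_Z)=0$, and
$$0\leq\chi(\cK^{-1}|_Z)=\chi(\cO_Z)-\cK\cdot Z=1-\cK\cdot Z.$$
It follows that $Z$ is a single reduced curve and $\cK\cdot Z=1$. The bundle $\cK|_Z$ is globally generated with $h^0=2$. It defines a finite map $Z\to\PP^1_k$ of degree $1$, which must be an isomorphism. Adjunction gives $Z^2=-3$.
\end{proof}

\begin{proof}[Proof of Theorem A for $d=2$]
Suppose that $R$ has an $n$-cluster tilting module. By Theorem C(2), $n=2$. Completion does not change $\gr_\m(R)$, so by Proposition \ref{completion} we may assume that $R$ is complete. It is then rational by Theorem C(1) and \ref{pseudo}, and Proposition \ref{curve} applies.

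Put $I_j=H^0(\cO_Y(-jZ))$, so that $I_1=\m$. By (L1),
$$\bigoplus_{j\geq0}I_j/I_{j+1}\cong\bigoplus_{j\geq0}H^0(\PP^1_k,\cO(3j))=k[s^3,s^2t,st^2,t^3].$$
This algebra is generated in degree one, so $I_j=\m^j+I_l$ for all $l\geq j$. Since $\bigcap_lI_l=0$, Chevalley's lemma gives $I_l\subset\m^j$ for large $l$. Thus $I_j=\m^j$, and (2) holds.

Conversely, assume (2), and suppose first that $R$ is complete. It is a normal domain because $\gr_\m(R)$ is. Let $Y$ be the blow-up of $\m$. Its exceptional Cartier divisor is $Z\cong\PP^1_k$, with $\cO_Z(-Z)=\cO(3)$. So $Y$ is regular and $\cK\cdot Z=1$. The theorem on formal functions gives $H^1(\cO_Y)=H^1(\cK^{-1})=0$. In particular $R$ is rational, $Y$ is its minimal resolution, and \ref{surfaces} applies.

Let $X\in\MCM(R)$, and write $\wt X|_Z=\bigoplus\cO(a_i)$ with $a_i\geq0$. By \eqref{sandwich} and (L1) we have $H^0(\wt X(Z)|_Z)=0$, so all $a_i\leq2$. The sheaves $\wt X\otimes\cK^{-a_i}(-Z)$ are then globally generated and have no $H^1$. Hence the decomposition on $Z$ lifts to a map $\bigoplus\cK^{a_i}\to\wt X$. This is an isomorphism along $Z$, and so everywhere. Thus $X$ is a sum of copies of $R$, $\omega$ and $L=H^0(\cK^2)$.

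Lift a basis of $H^0(\cK|_Z)$ to sections $s_1,s_2$ of $\cK$. They generate $\cK$ and give a Koszul sequence $\ses{\cK^{-1}}{\cO_Y^{\oplus2}}{\cK}$. From it and its twist by $\cK$ we obtain exact sequences
$$\ses{H^0(\cK^{-1})}{R^{\oplus2}}{\omega},\qquad\ses{R}{\omega^{\oplus2}}{L}.$$
The dual of the first inclusion is the map $(-s_2,s_1)\colon R^{\oplus2}\to H^0(U,\cK)=\omega$, which is onto. So $\Ext^1_R(\omega,R)=0$, and $R\oplus\omega$ is rigid. The second sequence now verifies condition (2) of Lemma \ref{criterion}. Hence $R\oplus\omega$ is $2$-cluster tilting. That sequence does not split, since $\omega$ is not free, so $\Ext^1_R(L,R)\neq0$.

Finally, let $R$ be arbitrary. Choose a non-free $X\in\MCM(R)$, and let $\ses{R^{\oplus a}}{N}{X}$ be the extension defined by generators of $\Ext^1_R(X,R)$. Then $\Ext^1_R(N,R)=0$, and $N$ is not free because $X$ has infinite projective dimension. So $\wh N$ has no summand $L$, and it has a summand $\omega_{\wh R}$. By the complete case and Proposition \ref{completion}, $R\oplus N$ is $2$-cluster tilting.
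\end{proof}

\section{Hypersurfaces of higher dimension}\label{hyper}

Over $\CC$ one can refine the argument of Section \ref{rational} by using all of Hochschild homology. Buchweitz and Hille \cite{BH} used its vanishing in negative degrees in a similar way for varieties with a tilting object. We write $\wt\alpha(f)$ for the minimal exponent of $f$. Together with \ref{criterion}, \ref{isolated} and \ref{completion}, the following result proves Theorem C(3).

\begin{thm}\label{exponent}
Let $R=\CC[[x_0,\dots,x_d]]/(f)$ be an isolated singularity with $d\geq3$. Suppose that $\gl\End_R(M)<\infty$ for a generator $M$. Then $\wt\alpha(f)>\lfloor d/2\rfloor$. The corank of $f$ is at most $5$, and at most $2$ if $d$ is even.
\end{thm}

By finite determinacy we may take $f$ to be a polynomial. Let $R_0$ be the local ring of $\{f=0\}$ at the origin, with punctured spectrum $U_0$. Let $Y_0\to\Spec R_0$ be a log resolution which is an isomorphism over $U_0$, with reduced exceptional divisor $E$. Write $\Omega^p=\Omega^p_{Y_0/\CC}$, and put
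$$b^{p,q}=\dim H^q(\Omega^p(\log E)(-E))\ \ (q>0),\qquad\ell^{p,q}=\dim H^q(\Omega^p(\log E)|_E).$$
We need the following facts, due to Steenbrink, Friedman--Laza and others. We quote them from \cite{FL}; the analytic groups used there agree with ours by GAGA.
\begin{itemize}
\item[(H1)] $b^{p,q}=0$ for $p+q>d$ \cite[2.2]{FL}.
\item[(H2)] For $p+q<d$, the map $H^q(\Omega^p/\Omega^p(\log E)(-E))\to H^q(\Omega^p(\log E)|_E)$ is onto. It is a graded piece, for the Hodge filtration, of the surjection from $H^{p+q}(E,\CC)$ to the cohomology of the link \cite[2.1, 2.3, 2.6]{FL}.
\item[(H3)] $\ell^{p,q}=0$ for $p+q=d-2$, as the link is $(d-2)$-connected.
\item[(H4)] The singularity is $j$-rational if and only if $\wt\alpha(f)>j+1$, and $0$-rational means rational. If it is $(j-1)$-rational and $b^{j,d-1-j}=0$, then $b^{j,q}=0$ for all $q>0$. If moreover $\ell^{j,d-1-j}=0$, then it is $j$-rational \cite[1.3, 1.8, 1.15]{FL}.
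\end{itemize}

\begin{lem}\label{hochschild}
Under the hypotheses of Theorem \ref{exponent}, the restriction $H^q(Y_0,\Omega^p)\to H^q(U_0,\Omega^p)$ is zero for $q>p$.
\end{lem}

\begin{proof}
Let $\pi\colon Y\to\Spec R$ and $U$ be the base changes of $Y_0$ and $U_0$ to $R$, and let $\rho\colon Y\to Y_0$ be the projection. With $A$ and $e$ as in \ref{approx}, consider the functors of $\CC$-linear dg categories
$$\perf(Y_0)\to\perf(A)\to\perf(U)$$
given by $\cF\mapsto\RG(Y,\rho^*\cF\otimes^{\mathbf L}\pi^*(M^*))$ and $P\mapsto(Pe)|_U$. The first is defined because $\pi$ is proper and $\gl A<\infty$, and the second because $U$ is regular. Since $M^*e=R$, the composite is pullback along $U\to Y_0$. An ordinary algebra has no Hochschild homology in negative degrees. So this pullback is zero on $\HH_i$ for $i<0$.

By \cite{Ke}, the Hochschild homology of the perfect complexes on a quasi-compact separated $\CC$-scheme $W$ is naturally the hypercohomology of its sheafified Hochschild complex. The Hochschild--Kostant--Rosenberg map
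$$\HH_i(W)\to\bigoplus_{p-q=i}H^q(W,\Omega^p_{W/\CC})$$
is natural in $W$, and it is bijective for the essentially smooth scheme $Y_0$. Hence $H^q(Y_0,\Omega^p)\to H^q(U,\Omega^p_{U/\CC})$ is zero for $q>p$.

Differentiation of power series gives a left inverse to $\rho^*\Omega^p|_U\to\Omega^p_{U/\CC}$. So the map from $H^q(Y_0,\Omega^p)$ to $H^q(U,\rho^*\Omega^p)=H^q(U_0,\Omega^p)\otimes_{R_0}R$ is zero. We conclude by faithful flatness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exponent}]
Let $q>p$ and $p+q<d$. The zero map of Lemma \ref{hochschild} factors as
$$H^q(Y_0,\Omega^p)\to H^q(Y_0,\Omega^p(\log E))\to H^q(U_0,\Omega^p).$$
The second arrow is injective, since $H^q_E(\Omega^p(\log E))$ is dual to $H^{d-q}(\Omega^{d-p}(\log E)(-E))$, which vanishes by (H1). The first arrow is surjective. Indeed, the map $H^q(\Omega^p(\log E))\to H^q(\Omega^p(\log E)/\Omega^p)$ factors through $H^q(\Omega^p(\log E)|_E)$, so it is zero by (H2). Therefore $H^q(Y_0,\Omega^p(\log E))=0$.

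Taking $p=0$ shows that the singularity is rational. Suppose it is $(j-1)$-rational, where $1\leq j\leq\lfloor d/2\rfloor-1$. Put $q=d-1-j$, so that $q>j$. The cohomology sequence of
$$\ses{\Omega^j(\log E)(-E)}{\Omega^j(\log E)}{\Omega^j(\log E)|_E}$$
and the vanishing just proved give $b^{j,q}\leq\ell^{j,q-1}$ and $\ell^{j,q}\leq b^{j,q+1}$. By (H3), $b^{j,q}=0$. By (H4), $b^{j,q+1}=0$, so $\ell^{j,q}=0$ and the singularity is $j$-rational. By induction, $\wt\alpha(f)>\lfloor d/2\rfloor$.

Let $c$ be the corank. After a change of coordinates, $f$ is the sum of $d+1-c$ squares of variables and a series of order at least $3$ in the other $c$ variables. The minimal exponent is additive for such sums (Thom--Sebastiani). For a singular germ it is at most the number of variables divided by the multiplicity \cite[Theorem E]{MP}. Hence
$$\lfloor d/2\rfloor<\wt\alpha(f)\leq\frac{d+1-c}{2}+\frac c3=\frac{d+1}{2}-\frac c6.$$
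This gives $c<6$ for $d$ odd and $c<3$ for $d$ even.
\end{proof}

\begin{eg}
The constant $\lfloor d/2\rfloor$ cannot be raised. For odd $d$, the hypersurface $x_0^r+x_1^r+x_2^2+\dots+x_d^2$ has a $2$-cluster tilting module, by Theorem \ref{known} and Kn\"orrer periodicity. Its minimal exponent is $(d-1)/2+2/r$. For even $d$, the hypersurface $x_0^r+x_1^2+\dots+x_d^2$ has finite Cohen-Macaulay type and minimal exponent $d/2+1/r$. We do not know whether corank $5$ occurs.
\end{eg}

\end{document}
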